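\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\aff}{{\mathbb A}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\lm}{lm}

\begin{document}

\title{Smooth unirational hypersurfaces of every Fano degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For which $n$ and $d$ does $\pp^n$ contain a smooth unirational hypersurface
of degree $d$? In characteristic zero it is necessary that $d \le n$, and we
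prove that this is also sufficient. The examples are explicit, are
unirational over $\qq$, and include all Klein hypersurfaces with $d\le n$.
Taking $d=n$, we obtain unirational, birationally superrigid hypersurfaces in
every dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field $K$ is {\it unirational over $K$} if there is a
dominant rational map from some projective space to $X$ which is defined over
$K$. When no field is named, we mean $K=\cc$. For $d \ge 3$, let $\nu(d)$ be
the least $n \ge 2$ for which $\pp^n$ contains a smooth unirational
hypersurface of degree $d$. The word ``smooth'' is essential: an irreducible
form which is linear in one variable defines a rational hypersurface, whatever
its degree.

The lower bound for $\nu(d)$ is classical; its proof is recalled in section two.

\begin{theorem}\label{T:nec}
If $n \ge 2$ and a smooth hypersurface of degree $d$ in $\pp^n_\cc$ is
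unirational, then $d \le n$.
\end{theorem}

Upper bounds begin with Morin \cite{Mo}, who showed that a general
hypersurface of degree $d$ is unirational once $n$ is large enough. Harris,
Mazur and Pandharipande \cite{HMP} extended this to all smooth hypersurfaces,
and Beheshti and Riedl \cite{BR1} showed that $n \ge 2^{d!}$ suffices. For
general hypersurfaces, there is a recent improvement.

\begin{theorem}[Cheng \cite{Ch}]\label{T:cheng}
If $d \ge 6$ and $n \ge 2^{(d-1)2^{d-5}}$, then a general hypersurface of
degree $d$ in $\pp^n$ is unirational.
\end{theorem}

In low degree, special hypersurfaces are known to do better. Cubic surfaces
are rational, so $\nu(3)=3$. In 1960, B.~Segre \cite{Se} found a smooth
unirational quartic threefold, so $\nu(4)=4$; for more quartics, see
\cite{IM,Mar,Z,Mas1}. Special quintics are treated in \cite{CMM,Mas1}. We know
of no earlier smooth unirational hypersurface of degree $n$ in $\pp^n_\cc$ with
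$n \ge 5$, and of no upper bound for $\nu(d)$ in the literature which grows
more slowly than doubly exponentially in $d$.

Unirationality is expected to be the exception when $d$ is close to $n$.
Koll\'ar \cite[4.1.6]{K1} conjectured that most rationally connected varieties
are not unirational. General hypersurfaces of degree $n$ in $\pp^n$ are the
standard candidates, and \cite{BS,BR2} give evidence by restricting the
rational surfaces which they can contain.

We shall show that Theorem \ref{T:nec} is nevertheless sharp in every degree.
Our examples all have one shape.

\begin{definition}
Let $d \ge 3$ and $r \ge 0$. A {\it chain form} of degree $d$ over $K$ is a
form in $x_1,\dots,x_d$ and $z=(z_0,\dots,z_r)$ which can be written as
\begin{equation}\label{E:chain}
\sum_{i=1}^{d-1}\ga_i x_i^{d-1}x_{i+1} + \ga_d x_d^{d-1}z_0
+ \sum_{i=1}^d x_iA_i(z) + B(z),
\end{equation}
where $\ga_i \in K^*$, and $A_i$ and $B$ are arbitrary forms over $K$,
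possibly zero, of degrees $d-1$ and $d$.
\end{definition}

A chain form defines a hypersurface in $\pp^n$, where $n=d+r$. If $n \ge d$,
then on putting $z_j = x_{d+1+j}$ we see that
\begin{align}
C_{n,d} &= x_1^{d-1}x_2 + x_2^{d-1}x_3+\dots + x_n^{d-1}x_{n+1} + x_{n+1}^d,
\label{E:C}\\
L_{n,d} &= x_1^{d-1}x_2 + x_2^{d-1}x_3+\dots + x_n^{d-1}x_{n+1}
+ x_{n+1}^{d-1}x_1 \label{E:L}
\end{align}
are chain forms. The second defines the {\it Klein hypersurface}.

\begin{theorem}[Main Theorem]\label{MT}
Suppose $n \ge d \ge 3$, and let $K$ be a field whose characteristic is zero
or greater than $d$.
\begin{enumerate}
\item Every chain form of degree $d$ over $K$ defines a geometrically integral
hypersurface which is unirational over $K$.
\item The hypersurface $C_{n,d}=0$ in $\pp^n$ is smooth and unirational over $K$.
\item In characteristic zero, the Klein hypersurface $L_{n,d}=0$ is smooth and
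unirational over $K$.
\item $\nu(d) = d$.
\item In characteristic zero, every smooth hypersurface of degree $d$ in
$\pp^r_K$, $r \ge 1$, is a linear section of a smooth hypersurface in
$\pp^{r+d}_K$ which is unirational over $K$.
\item If $d \ge 4$, then there is a family of smooth unirational hypersurfaces
of degree $d$ in $\pp^d_\cc$ whose image in the moduli space has dimension $d$.
\end{enumerate}
\end{theorem}

All the work lies in (1). For instance, the smooth quintic fourfold
\[
x_1^4x_2+x_2^4x_3+x_3^4x_4+x_4^4x_5+x_5^4x_6+x_6^5=0
\]
is unirational over $\qq$. For $d=10$, the bound computed in \cite{Ch} is close
to $2^{197}$, while $\nu(10)=10$. That bound concerns general hypersurfaces,
however, and we prove nothing about those.

A theorem of de Fernex \cite{dF}, which extends that of Iskovskikh and Manin
\cite{IM}, says that every smooth complex hypersurface of degree $n$ in $\pp^n$,
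$n \ge 4$, is birationally superrigid. In particular, it is not rational and all
its birational self-maps are automorphisms. Combining this with (2), we get
the following.

\begin{corollary}\label{C:rigid}
For every $n \ge 4$, the hypersurface $C_{n,n}=0$ is unirational over $\qq$ and
birationally superrigid over $\cc$. Its rational points are Zariski dense.
\end{corollary}

The proof of (1) grows out of identities such as these, for $d=3,4,5$:
\begin{equation}\label{E:three}
(t-1)^2t - t^2(t+1) + 3(t+1)^2 = 7t+3,
\end{equation}
\begin{equation}\label{E:four}
5(t-1)^3t - 14t^3(t+1) + 9(t+1)^3(t+2) - 16(t+2)^3 = -134t-110,
\end{equation}
\begin{equation}\label{E:five}
\begin{gathered}
221(t-2)^4(t-1) - 858(t-1)^4t + 1203t^4(t+1) \\
- 566(t+1)^4(t+2) + 750(t+2)^4 = 28656t+7332.
\end{gathered}
\end{equation}
Their existence is no surprise, since any $d$ polynomials of degree at most $d$
are linearly dependent modulo $1$ and $t$. What matters is that, up to a common
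factor, the coefficients can be moved inside the linear factors {\it without
extracting roots}. Thus \eqref{E:three} says that
\begin{equation}\label{E:absorb}
\begin{gathered}
x_1 = 9s^3(t-1),\quad x_2 = 3s^2t,\quad x_3 = -27s^4(t+1) \\
\implies x_1^2x_2+x_2^2x_3+x_3^2 = 243s^8(7t+3).
\end{gathered}
\end{equation}
We may now give the left-hand side any value we like by solving for $t$.
Varying $s$ and the roots of the linear factors produces the parameterization.

The paper is arranged as follows. In section two, we deduce (2)--(6) from (1)
and explain why the coefficients can always be absorbed as in \eqref{E:absorb}.
In section three, we study how these coefficients depend on the roots. Section
four shows that the resulting map is dominant, which proves (1). Section five
compares the construction with earlier ones and lists some questions.

\section{Some short proofs, and a monomial map}

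From now on, $d \ge 3$, $e=d-1$, and $K$ has characteristic zero or greater than
$d$. Thus $d$, $e!$ and the $\binom ej$, $0 \le j \le e$, are non-zero in $K$.

\begin{proof}[Proof of Theorem \ref{T:nec}]
The canonical bundle of the hypersurface is $\mathcal O(d-n-1)$, which has a
non-zero section if $d>n$. In characteristic zero, a dominant rational map from
a projective space would pull this section back to a non-zero regular
differential form of positive degree. Projective space has no such form.
\end{proof}

Call a form {\it nonsingular} if its partial derivatives have no common zero
over $\overline K$ other than the origin. By Euler's identity, a form of degree
$d$ is nonsingular exactly when its hypersurface is smooth. A form in no
variables counts as nonsingular.

\begin{lemma}\label{L:smooth}
Suppose that $B(z_0,\dots,z_r)$ has degree $d$, and that both $B$ and
$B(0,z_1,\dots,z_r)$ are nonsingular. Then, for each $m \ge 1$, so is
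\[
F = x_1^ex_2+\dots+x_{m-1}^ex_m+x_m^ez_0+B(z).
\]
\end{lemma}
\begin{proof}
Write $x_0=0$, $x_{m+1}=z_0$ and $v_i=x_i^ex_{i+1}$, and suppose that all the
partials of $F$ vanish at a point. For $1 \le i \le m$,
\begin{equation}\label{E:partials}
\frac{\partial F}{\partial x_i} = x_{i-1}^e+e\,x_i^{e-1}x_{i+1}, \qquad
x_i\frac{\partial F}{\partial x_i} = v_{i-1}+e\,v_i.
\end{equation}
Since $v_0=0$, the second formula gives $v_1=\dots=v_m=0$. As $e\ge2$, it
follows that $x_i^{e-1}x_{i+1}=0$, so the first formula gives
$x_1=\dots=x_{m-1}=0$. Also $x_mz_0=0$.

If $x_m=0$, then all the partials of $B$ vanish, so $z=0$ and the point is the
origin. If $x_m \neq 0$, then $z_0=0$ and the partials of $B(0,z_1,\dots,z_r)$
vanish. Again $z=0$, and now $\partial F/\partial z_0=x_m^e\neq0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}(2)--(6), assuming (1)]
\

(2) Apply (1), and Lemma \ref{L:smooth} with $m=n$, $r=0$ and $B=z_0^d$.

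(3) By (1), only smoothness is in question. The formulas \eqref{E:partials} hold
for $L_{n,d}$, with indices taken modulo $n+1$. At a common zero of the partials,
$v_i=(-e)^{n+1}v_i$, so every $v_i$ vanishes. As before, every $x_{i-1}$ then
vanishes.

(4) Combine (2) with Theorem \ref{T:nec}.

(5) Let the hypersurface be $B(z)=0$. By Bertini's theorem, we may choose
coordinates over $K$ so that $z_0=0$ meets it transversally. The form $F$ of
Lemma \ref{L:smooth}, with $m=d$, is then a nonsingular chain form, and it
restricts to $B$ on the subspace $x_1=\dots=x_d=0$.

(6) Write $C=C_{d,d}$ and $C_i=\partial C/\partial x_i$. For $\al\in\cc^d$ near
$0$,
\[
F_\al=C+(\al_1x_1+\dots+\al_dx_d)\,x_{d+1}^e
\]
is a nonsingular chain form. It suffices to show that the map
$(g,\al)\mapsto F_\al\circ g$ on $GL_{d+1}\times\cc^d$ has injective differential
at $(1,0)$. Its image then has dimension $(d+1)^2+d$, while orbits have dimension
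at most $(d+1)^2$. So suppose that, for some linear forms $\ell_i$,
\begin{equation}\label{E:ks}
(\al_1x_1+\dots+\al_dx_d)\,x_{d+1}^e=\sum_{i=1}^{d+1}\ell_iC_i .
\end{equation}
Here $C_{d+1}=x_d^e+d\,x_{d+1}^e$, and the other $C_i$ are given by
\eqref{E:partials}. Since $e\ge3$, the monomials $x_jx_d^e$ and $x_jx_{d+1}^e$
with $j\le d$ cannot occur in $\ell_iC_i$ for $i\le d$. The coefficient of
$x_jx_d^e$ in \eqref{E:ks} shows that $x_j$ does not occur in $\ell_{d+1}$, and
the coefficient of $x_jx_{d+1}^e$ then shows that $\al_j=0$. Finally, the $C_i$
are a regular sequence of forms of degree $e>1$, so they have no linear syzygy
and all the $\ell_i$ vanish.
\end{proof}

We turn to (1), which is really a statement about affine space. In the rest of
the paper, $x=(x_1,\dots,x_d)$, $x_{d+1}=1$, $\ga_1,\dots,\ga_d\in K^*$, and
\begin{equation}\label{E:Phi}
v_i(x)=x_i^ex_{i+1},\qquad u_i(x)=\ga_iv_i(x),\qquad
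\Phi(x)=\sum_{i=1}^du_i(x).
\end{equation}
Note that $v_d=x_d^e$. Let $\gm$ denote the multiplicative group, and define a
homomorphism
\[
\mu:\gm^d\to\gm^{d-1},\qquad
\mu(x)=\left(\frac{v_2}{v_1},\frac{v_3}{v_2},\dots,\frac{v_d}{v_{d-1}}\right).
\]
The next lemma says that these ratios can be prescribed rationally.

\begin{lemma}\label{L:mono}
There are a monomial map $\sigma:\gm^{d-1}\to\gm^d$ and integers
$w,w_1,\dots,w_d$ such that
\[
(y,s)\mapsto \sigma(y)\cdot(s^{w_1},\dots,s^{w_d})
\]
is an isomorphism $\gm^{d-1}\times\gm\to\gm^d$ whose composition with $\mu$ is
$(y,s)\mapsto y$. Moreover, $0<w_i<w$, and if $x_i$ is given weight $w_i$, then
every $v_i$ has weight $w$.
\end{lemma}
\begin{proof}
The components of $\mu$ generate the same group of Laurent monomials as do the
$v_i/v_d$, $1\le i\le d-1$. The exponent vectors of the latter are
\[
e\,\epsilon_i+\epsilon_{i+1}-e\,\epsilon_d,\qquad 1\le i\le d-1,
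\]
where the $\epsilon_i$ are the unit vectors in $\zz^d$. Take these as the rows
of a matrix. Deleting the last column leaves a triangular matrix with determinant
$e^{d-1}$. Deleting the first column leaves a matrix congruent to the identity
modulo $e$. These two minors are relatively prime, so the rows generate a direct
summand of $\zz^d$ of rank $d-1$. The exponent vectors of the components of $\mu$
therefore extend to a basis of $\zz^d$. This basis defines a monomial change of
coordinates on $\gm^d$ which turns $\mu$ into a projection, and the first
assertion follows.

Since $(s^{w_1},\dots,s^{w_d})$ lies in the kernel of $\mu$, the integers
$ew_i+w_{i+1}$, with $w_{d+1}=0$, have a common value $w$. If $w=0$, then every
$w_i$ is zero, which is impossible. After replacing $s$ by $1/s$ if necessary,
we have $w>0$. Then $w_i=(w-w_{i+1})/e$ gives $0<w_i<w$ by descending induction.
\end{proof}

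For $d=3$ we have $(w_1,w_2,w_3;w)=(3,2,4;8)$, as in \eqref{E:absorb}. For $d=5$,
the weights are $(205,204,208,192,256;1024)$.

\begin{lemma}\label{L:irr}
If $\La\in K[x]$ has degree at most one, then $\Phi+\La$ is irreducible over
$\overline K$.
\end{lemma}
\begin{proof}
The weights in Lemma \ref{L:mono} are positive, and $\Phi$ is the part of
$\Phi+\La$ of highest weight. So it is enough to treat $\Phi$. Write
$\Phi=\ga_1x_2x_1^e+\Psi(x_2,\dots,x_d)$. As $d\ge3$, the term $\ga_dx_d^e$ shows
that $x_2\nmid\Psi$. Hence $\Phi$ has no non-constant factor which is free of
$x_1$. Modulo $x_2$, the polynomial $\Phi$ is non-zero and free of $x_1$. If it
were a product of two factors of positive degree in $x_1$, both of their leading
coefficients would thus be divisible by $x_2$. But the product of those
coefficients is $\ga_1x_2$.
\end{proof}

\section{The strategy, and a matrix of coefficients}

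We shall prove the following theorem.

\begin{theorem}\label{T:affine}
If $\La\in K[x]$ has degree at most one, then the hypersurface $\Phi+\La=0$ in
$\aff^d$ is unirational over $K$.
\end{theorem}

The plan is to find a rational family of lines on which $\Phi$ restricts to a
polynomial of degree at most one. The same is then true of $\Phi+\La$, so such a
line will usually meet the hypersurface in a single point, which can be computed
rationally.

Write a line as $x_i=a_i(1+\xi_it)$, and put $\xi_{d+1}=0$. Then
\begin{equation}\label{E:restrict}
\Phi=\sum_{i=1}^du_i(a)P_i(t),\qquad P_i(t)=(1+\xi_it)^e(1+\xi_{i+1}t).
\end{equation}
The coefficient of $t^j$ in $P_i$ is
\[
m_{ji}=\binom ej\xi_i^j+\binom e{j-1}\xi_i^{j-1}\xi_{i+1},\qquad 1\le i,j\le d.
\]
Let $M$ be the matrix with entries $m_{ji}$, whose columns are $i=1,\dots,d$ from
left to right and whose rows are $j=d,d-1,\dots,1$ from top to bottom. Let
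$\De=\det M$, let $\De_i$ be the minor obtained by deleting the bottom row and
column $i$, and let $c_i=(-1)^{d+i}\De_i$. These all lie in
$K[\xi_1,\dots,\xi_d]$. Expansion by cofactors gives
\begin{equation}\label{E:master}
\sum_{i=1}^dc_iP_i(t)=\sum_{i=1}^dc_i+\De\, t.
\end{equation}
Up to scaling and a translation of $t$, the identities
\eqref{E:three}--\eqref{E:five} are instances of \eqref{E:master}.

We need to know that \eqref{E:master} is not degenerate, and that the ratios of
its coefficients vary independently. Both facts can be read off from leading
monomials. Order the Laurent monomials lexicographically, with
$\xi_1>\dots>\xi_d$. Let $\lm(f)$ be the leading monomial of a non-zero
polynomial $f$, and put $\lm(f/g)=\lm(f)/\lm(g)$.

\begin{lemma}\label{L:minors}
The polynomials $\De,\De_1,\dots,\De_d$ are non-zero. The ratios
$q_i=c_{i+1}/c_i$ satisfy
\begin{equation}\label{E:lm}
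\lm(q_1)=\frac{\xi_1^e\xi_2}{\xi_2^e\xi_3},\qquad
\lm(q_i)=\left(\frac{\xi_i}{\xi_{i+1}}\right)^{d+1-i}\quad(2\le i\le d-1).
\end{equation}
\end{lemma}
\begin{proof}
For $j\le e$ we have $\lm(m_{ji})=\xi_i^j$, and in the top row
$m_{di}=\xi_i^e\xi_{i+1}$. So the only zero entry of $M$ is $m_{dd}$. Suppose
that $j>j'$ and $i<i'$. Then $m_{ji}m_{j'i'}\neq0$, and if
$m_{ji'}m_{j'i}\neq0$ as well, then
\[
\frac{\lm(m_{ji}m_{j'i'})}{\lm(m_{ji'}m_{j'i})}=
\begin{cases}
(\xi_i/\xi_{i'})^{j-j'} & \text{if } j<d,\\[2pt]
(\xi_i/\xi_{i'})^{e-j'}\,(\xi_{i+1}/\xi_{i'+1}) & \text{if } j=d.
\end{cases}
\]
In both cases the ratio is greater than $1$.

Now expand any one of $\De,\De_1,\dots,\De_d$ as a sum over permutations. The
diagonal term is non-zero, because its entry from the top row lies in column $1$
or $2$, and $d\ge3$. Any other non-zero term has an inversion, and undoing that
inversion gives a non-zero term with a strictly larger leading monomial. Hence
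the determinant is non-zero and has the same leading monomial as its diagonal
term.

The diagonals of $\De_{i+1}$ and $\De_i$ differ only in the $i$-th place, where
the entries are $m_{d+1-i,\,i}$ and $m_{d+1-i,\,i+1}$ respectively. This gives
\eqref{E:lm}.
\end{proof}

\begin{lemma}\label{L:jac}
The rational function
\[
J=\det\left(\frac{\xi_l}{q_i}\,\frac{\partial q_i}{\partial\xi_l}
\right)_{1\le i,l\le d-1}
\]
is not zero.
\end{lemma}
\begin{proof}
Let $R$ be the ring consisting of $0$ and the rational functions $f$ with
$\lm(f)\le1$. There is a ring homomorphism $\rho:R\to K$ which sends $f$ to its
leading coefficient if $\lm(f)=1$, and to $0$ otherwise.

Suppose that $f$ is a polynomial and that $\xi_l$ has exponent $k$ in $\lm(f)$.
Every monomial of $\xi_l\,\partial f/\partial\xi_l-kf$ is smaller than $\lm(f)$.
So $(\xi_l/f)\,\partial f/\partial\xi_l$ lies in $R$, and $\rho$ sends it to $k$.
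By taking differences, we see that this also holds for a quotient of polynomials.

Therefore $J\in R$, and $\rho(J)$ is the determinant of the matrix of exponents
of $\xi_1,\dots,\xi_{d-1}$ in \eqref{E:lm}. That matrix is upper triangular, with
diagonal $e,\,d-1,\,d-2,\dots,2$. Thus $\rho(J)=e\cdot e!\neq0$.
\end{proof}

\section{Completing the proof}

For $(a,b)\in\aff^d\times\aff^d$, let $E_j(a,b)$ be the coefficient of $t^j$ in
$\Phi(a+tb)$. Let $Z$ be the closed subscheme defined by
\[
E_2=E_3=\dots=E_d=0,
\]
and define $\pi:Z\to\aff^d$ by $\pi(a,b)=a$. The additive group acts on $Z$ by
moving the base point along the line:
\begin{equation}\label{E:action}
\tau\cdot(a,b)=(a+\tau b,\,b).
\end{equation}
Write $\Phi_i=\partial\Phi/\partial x_i$. We call a point $(a,b)$ of $Z$
{\it free} if
\begin{equation}\label{E:free}
1,\ \Phi_1(a+tb),\ \dots,\ \Phi_d(a+tb)
\end{equation}
span the space of polynomials in $t$ of degree at most $e$.

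\begin{lemma}\label{L:free}
A point of $Z$ is free if and only if $\pi$ is smooth of relative dimension one
at that point. The free points form an open set which is invariant under
\eqref{E:action}.
\end{lemma}
\begin{proof}
The derivative of $\Phi(a+tb)$ with respect to $b_i$ is $t\,\Phi_i(a+tb)$. So
$\partial E_j/\partial b_i$ is the coefficient of $t^{j-1}$ in $\Phi_i(a+tb)$, a
polynomial of degree at most $e$. Hence $(a,b)$ is free exactly when the
$(d-1)\times d$ matrix $(\partial E_j/\partial b_i)$, $2\le j\le d$, has rank
$d-1$. This is an open condition, and it is the Jacobian criterion for $\pi$ to
be smooth of relative dimension one. Finally, \eqref{E:action} replaces $t$ by
$t+\tau$ in \eqref{E:free}, which does not affect the spanning property.
\end{proof}

Let $U\subset\aff^d$ be the open set where $\De_1\cdots\De_d\neq0$; it is
non-empty by Lemma \ref{L:minors}. Let $W$ be the open subscheme of $Z$ on which
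every $a_i$ is non-zero and the point $\xi=(b_1/a_1,\dots,b_d/a_d)$ lies in $U$.

\begin{theorem}\label{T:W}
The scheme $W$ is isomorphic over $K$ to $U\times\gm$, and it has a non-empty
open subset of free points.
\end{theorem}
\begin{proof}
Use $(a,\xi)\in\gm^d\times U$ as coordinates. By \eqref{E:restrict}, the
equations of $W$ are
\[
\sum_{i=1}^dm_{ji}(\xi)\,u_i(a)=0,\qquad 2\le j\le d.
\]
The $c_i(\xi)$ and $u_i(a)$ are all units, so by Cramer's rule these equations
generate the same ideal as do the equations $u_{i+1}(a)/u_i(a)=q_i(\xi)$,
$1\le i\le d-1$. That is, $W$ is defined by
\begin{equation}\label{E:fibre}
\mu(a)=Q(\xi),\qquad\text{where }
Q=\left(\frac{\ga_iq_i}{\ga_{i+1}}\right)_{1\le i\le d-1}:U\to\gm^{d-1}.
\end{equation}
By Lemma \ref{L:mono}, the formulas
\begin{equation}\label{E:param}
a=\sigma(Q(\xi))\cdot(s^{w_1},\dots,s^{w_d}),\qquad b_i=a_i\xi_i
\end{equation}
give an isomorphism $U\times\gm\to W$.

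By \eqref{E:fibre}, the map $\pi:W\to\gm^d$ is the base change of $Q$ by $\mu$.
By Lemma \ref{L:jac}, $Q$ is smooth of relative dimension one on a non-empty open
subset of $U$. So is $\pi$ at all the points of $W$ above this subset, and these
points are free by Lemma \ref{L:free}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:affine}]
Write $\La=\al_0+\sum\al_ix_i$ and $F=\Phi+\La$, and let $V$ be the hypersurface
$F=0$. It is geometrically integral by Lemma \ref{L:irr}. On $Z$ we have
\begin{equation}\label{E:linear}
F(a+tb)=F(a)+t\,D(a,b)
\end{equation}
for a regular function $D$, which is invariant under \eqref{E:action}.

We first check that $D$ does not vanish identically on $W$. On $W$, we have
$u_i(a)=c_i(\xi)u_d(a)/c_d(\xi)$, so \eqref{E:restrict} and \eqref{E:master} give
\[
D=\frac{\De(\xi)}{c_d(\xi)}\,u_d(a)+\sum_{i=1}^d\al_i\xi_ia_i.
\]
Fix $\xi\in U(\overline K)$ with $\De(\xi)\neq0$, as Lemma \ref{L:minors} allows,
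and substitute \eqref{E:param}. The first term is a non-zero multiple of $s^w$.
The others are multiples of the $s^{w_i}$, and $w_i<w$. So $D$ is a non-zero
polynomial in $s$.

On the open subset of $Z$ where $D\neq0$, define
\begin{equation}\label{E:psi}
\psi(a,b)=a-\frac{F(a)}{D(a,b)}\,b.
\end{equation}
By \eqref{E:linear}, $\psi$ takes its values in $V$. Composing with
\eqref{E:param}, we obtain a rational map $\aff^{d+1}\dashrightarrow V$ over $K$.
It remains to show that this map is dominant, and for this we may work over
$\overline K$.

Let $W'$ be the set of free points of $W$ at which $D\neq0$. As $W$ is
irreducible, $W'$ is a non-empty irreducible open subset of $Z$. Let $Z'$ be the
union of its translates under \eqref{E:action}. Then $Z'$ is open in $Z$. It is
also irreducible, being the image of $\aff^1\times W'$, and so $W'$ is dense in
$Z'$. By invariance, every point of $Z'$ is free and has $D\neq0$.

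By Lemma \ref{L:free}, $\pi$ is smooth on $Z'$, so $\pi(Z')$ is open in $\aff^d$.
This open set meets $V$: any point $(a,b)\in Z'$ has the translate
$(\psi(a,b),b)\in Z'$, which $\pi$ maps into $V$. Thus $\pi(Z')\cap V$ is a
non-empty open subset of $V$, and hence is dense. If $a$ belongs to this subset,
choose $b$ with $(a,b)\in Z'$. Then $F(a)=0$, so $\psi(a,b)=a$. Therefore
$\psi(Z')$ is dense in $V$. Since $W'$ is dense in $Z'$, the set $\psi(W')$ is
dense in $V$ too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}(1)]
Let $G$ be the chain form \eqref{E:chain}, and put $z_0=1$. Over the field
$K'=K(z_1,\dots,z_r)$, the resulting polynomial has the shape $\Phi+\La$, where
$\La$ has degree at most one in $x$.

By Lemma \ref{L:irr}, this polynomial is irreducible over
$\overline K(z_1,\dots,z_r)$. The coefficient of $x_1^ex_2$ in $G$ is the
constant $\ga_1$, so $G$ has no non-constant factor involving only $z$. By
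Gauss's lemma, $G$ is irreducible over $\overline K$.

The function field of $G=0$ is that of the hypersurface $\Phi+\La=0$ over $K'$.
By the proof of Theorem \ref{T:affine}, applied over $K'$, it embeds in
$K(z_1,\dots,z_r,\xi_1,\dots,\xi_d,s)$. This is a purely transcendental extension
of $K$.
\end{proof}

\section{Final remarks}

\subsection{Sources of the construction}

In projective terms, a general line of our family meets the hypersurface with
multiplicity $d-1$ at a point of the hyperplane $z_0=0$, and \eqref{E:psi} is its
remaining intersection. The idea of taking the residual points of such lines is
an old one. It underlies Segre's quartic \cite{Se} (see also \cite[\S9]{IM}), and
it is developed for all degrees by Cheng \cite{Ch}, who calls these lines
{\it penultimate tangents}. There one chooses the point of contact and then
solves equations of degrees $1,2,\dots,d-2$ for the direction. Solving these
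rationally is what requires so many variables. Here we choose instead the
parameters $t=-1/\xi_i$ at which the line crosses the coordinate hyperplanes, and
the equations become linear in the monomials $u_i$.

Treating the monomials of an equation as coordinates is also a familiar device.
Koll\'ar \cite{K2} and Esser \cite{E} use it to show that certain weighted
hypersurfaces, including some of the shape \eqref{E:L} with varying exponents,
are rational. In Corollary \ref{C:rigid} rationality is impossible, and the
monomials do not generate the function field. Lemma \ref{L:mono} recovers the
coordinates from their ratios at the cost of one new parameter $s$, and the
parameter $t$ along the line is then used to satisfy the equation.

\subsection{Consequences for rational surfaces and rational points}

A unirational complex variety of dimension at least two is swept out by rational
surfaces. Koll\'ar has proposed to prove non-unirationality by showing that this
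fails; see \cite{BS,BR2}. By Corollary \ref{C:rigid}, no such argument can apply
to {\it all} smooth hypersurfaces of degree $n$ in $\pp^n$, however large $n$ is.
By Theorem \ref{MT}(6), the exceptions form a set of dimension at least $n$ in
the moduli space.

The parameterization needs no extension of the ground field, whatever the $\ga_i$
may be. For example, if $n\ge d\ge3$ and $\ga_1,\dots,\ga_{n+1}$ are any non-zero
rational numbers, then the rational solutions of
\[
\ga_1x_1^{d-1}x_2+\dots+\ga_nx_n^{d-1}x_{n+1}+\ga_{n+1}x_{n+1}^d=0
\]
are Zariski dense in this hypersurface.

\subsection{Questions}

Is the Fermat hypersurface of degree $d$ in $\pp^n$ unirational for all $n\ge d$,
or at least for $n$ bounded below by a polynomial in $d$? Our proof breaks down
at Lemma \ref{L:mono}. The ratios of the monomials $x_1^d,\dots,x_d^d$ generate a
lattice of index $d^{d-1}$ in its saturation, so $d-1$ roots would have to be
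extracted.

Does every family of Fano complete intersections, or of Fano cyclic covers of
projective space, have a smooth unirational member? The sextic double solids are
a natural first case. Unirational ones with terminal singularities are
constructed in \cite{Mas2}.

Finally, our assumption on the characteristic is used for smoothness and in
Lemmas \ref{L:minors} and \ref{L:jac}. Theorem \ref{T:nec} fails in positive
characteristic \cite{Sh}. Is it still true, over every field, that $\pp^n$
contains a smooth unirational hypersurface of each degree $d\le n$?

\begin{thebibliography}{99}

\bibitem{BR1} R. Beheshti and E. Riedl, {\it Linear subspaces of hypersurfaces},
Duke Math. J. {\bf 170} (2021), 2263--2288.

\bibitem{BR2} R. Beheshti and E. Riedl, {\it Restrictions on rational surfaces
lying in very general hypersurfaces}, arXiv:2107.13584.

\bibitem{BS} R. Beheshti and J. M. Starr, {\it Rational surfaces in index-one
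Fano hypersurfaces}, J. Algebraic Geom. {\bf 17} (2008); arXiv:math/0601710.

\bibitem{Ch} R. Cheng, {\it Unirationality of hypersurfaces via highly tangent
lines}, arXiv:2511.07545.

\bibitem{CMM} A. Conte, M. Marchisio and J. P. Murre, {\it On the unirationality
of the quintic hypersurface containing a 3-dimensional linear space}, Atti Accad.
Sci. Torino Cl. Sci. Fis. Mat. Natur. {\bf 142} (2008).

\bibitem{dF} T. de Fernex, {\it Birationally rigid hypersurfaces}, Invent. Math.
{\bf 192} (2013), 533--566; erratum, {\bf 203} (2016), 675--680.

\bibitem{E} L. Esser, {\it Rational weighted projective hypersurfaces}, preprint,
2024.

\bibitem{HMP} J. Harris, B. Mazur and R. Pandharipande, {\it Hypersurfaces of low
degree}, Duke Math. J. {\bf 95} (1998), 125--160.

\bibitem{IM} V. A. Iskovskikh and Yu. I. Manin, {\it Three-dimensional quartics
and counterexamples to the L\"uroth problem}, Math. USSR-Sb. {\bf 15} (1971),
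141--166.

\bibitem{K1} J. Koll\'ar, {\it Low degree polynomial equations: arithmetic,
geometry and topology}, arXiv:alg-geom/9607016.

\bibitem{K2} J. Koll\'ar, {\it Is there a topological Bogomolov--Miyaoka--Yau
inequality?}, Pure Appl. Math. Q. {\bf 4} (2008), 203--236.

\bibitem{Mar} M. Marchisio, {\it Unirational quartic hypersurfaces}, Boll. Unione
Mat. Ital. Sez. B (8) {\bf 3} (2000), 301--314.

\bibitem{Mas1} A. Massarenti, {\it Quartic and quintic hypersurfaces with dense
rational points}, arXiv:2212.14626.

\bibitem{Mas2} A. Massarenti, {\it Unirational Fano threefolds},
arXiv:2608.22333.

\bibitem{Mo} U. Morin, {\it Sull'unirazionalit\`a dell'ipersuperficie algebrica
di qualunque ordine e dimensione sufficientemente alta}, Atti Secondo Congresso
Un. Mat. Ital. (Bologna, 1940), 298--302.

\bibitem{Se} B. Segre, {\it Variazione continua ed omotopia in geometria
algebrica}, Ann. Mat. Pura Appl. (4) {\bf 50} (1960), 149--186.

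\bibitem{Sh} T. Shioda, {\it An example of unirational surfaces in characteristic
$p$}, Math. Ann. {\bf 211} (1974), 233--236.

\bibitem{Z} N. Zak, {\it On unirationality of quartics over non algebraically
closed fields}, arXiv:0708.2495.

\end{thebibliography}

\end{document}
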